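\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\done}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{Transience and the Brownian Limit of Balanced Excited Random Walks in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A balanced excited random walk takes a simple random walk step in one set of coordinates on its first visit to a site, and in another set on later visits. This paper treats the walk as a strategy in a two-armed bandit problem and determines its long-run behavior in every dimension $d\geq3$. The fraction of time spent at new sites converges to a constant strictly between 0 and 1, the walk is strongly approximated by a nondegenerate Brownian motion, and it is transient. This settles the remaining three-dimensional case of a problem of Benjamini, Kozma and Schapira. The proof combines an occupation bound that is uniform over strategies with cut times of a planar projection.
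\end{abstract}

\section{Introduction}

A walker on $\Z^d$ has two arms, or step distributions. Arm 1 produces a simple random walk step in the first $d_1$ coordinates, and arm 2 produces one in the last $d_2$ coordinates. Every coordinate is served by at least one arm. She pulls arm 1 at sites that she has not seen before, and arm 2 at all other sites. The resulting process, denoted $M_d(d_1,d_2)$, is the \emph{balanced excited random walk}. It was introduced, with $d_1+d_2=d$, by Benjamini, Kozma and Schapira (2011). Its steps depend on its entire past, and there is no drift to carry it away from that past.

Benjamini, Kozma and Schapira proved that $M_4(2,2)$ is transient and posed the problem of the lower dimensions. Peres, Schapira and Sousi (2016) proved that $M_3(1,2)$ is transient. The other three-dimensional case, $M_3(2,1)$, has to our knowledge remained open. Nor do we know of a scaling limit for these walks in dimension three or four, except when the two arms coincide.

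We treat all $M_d(d_1,d_2)$ with $d\geq3$ at once. The number of sites visited by time $n$ is asymptotic to $pn$ for a constant $0<p<1$ (Theorem \ref{thm-range}). The walk stays close to a Brownian motion with nonsingular covariance (Theorem \ref{thm-bm}). It is transient, with the same logarithmic correction to its rate of escape as simple random walk (Theorem \ref{thm-escape}).

The approach starts from Chen, Epstein and Zhang (2022). They study sums whose terms are drawn from finitely many known distributions according to an arbitrary history-dependent strategy. They control all strategies simultaneously by evaluating the solution of a Bellman equation along the sum and telescoping, and they find that the arms matter in the limit only through their means and variances. The excited walk is one such strategy. We first ignore most of its definition and use only that each arm is pulled reasonably often. A test function argument then shows that any strategy with this property rarely visits a prescribed sparse set. We take that set to be a neighborhood of the walk's own remote past.

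This removes the long-range part of the self-interaction. The rest is removed by a planar projection of the walk, which is a time-changed simple random walk. Being recurrent, the projection has no global cut times. It does have cut times relative to long finite stretches of its past, and these suffice once the remote past has been excluded.

After a review of earlier work, Section \ref{sec-model} gives the model and the results. The Appendix contains the proofs.

\subsection{Related literature}

The excited random walk of Benjamini and Wilson (2003) has a drift at new sites. The drift produces regeneration times, from which B\'erard and Ram\'irez (2007) obtain a central limit theorem. The balanced walk has no such structure.

The proof for $M_3(1,2)$ by Peres, Schapira and Sousi (2016) rests on a dispersion inequality for martingales. Roughly, it tolerates a ratio $(\log n)^a$, with $a<1$, between the largest and smallest scales of the increments. In $M_3(2,1)$, the evident bound on a vertical displacement is the number of earlier visits to the current vertical line. That number is typically of order $\log n$, just outside this range. The argument here tolerates every power of $\log n$. Camarena, Panizo and Ram\'irez (2021) study the overlapping cases $d_1+d_2>d$, and prove transience for all cases with $d\geq5$ and most cases with $d=4$. Angel, Holmes and Ram\'irez (2023) bound the range of the planar walk $M_2(1,1)$.

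A second literature asks when \emph{every} strategy is transient. For centered, full-dimensional arms with more than two moments, Peres, Popov and Sousi (2013) prove this for two arms in dimension $d\geq3$. Eldan, Nazarov and Peres (2018) extend it to $d-1$ arms. No such statement covers $M_3(2,1)$, because always pulling either one of its arms gives a recurrent walk.

Two of our tools have well-known antecedents. The occupation bound (Lemma \ref{lem-abp}) is a discrete-time form of the Aleksandrov--Krylov estimate for controlled diffusions (Krylov 1980, Ch.~2). Lawler (1982) used an estimate of this type for walks in balanced random environments. Cut times of a simple random walk component were used by Bolthausen, Sznitman and Zeitouni (2003) to decouple a walk from its past. Their component has dimension at least five, so that global cut times have positive density. Our contribution is to combine the two tools so that a recurrent planar component is enough. The one deep input to Theorem \ref{thm-range} is Lawler's (1996) theorem on planar cut times.

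\section{The Model}\label{sec-model}

\subsection{Preliminaries}

Throughout,
\[
d\geq3,\qquad 1\leq d_1,d_2\leq d,\qquad d_1+d_2\geq d .
\]
Arm 1 is the uniform distribution on $\{\pm e_i:i\leq d_1\}$, and arm 2 is the uniform distribution on $\{\pm e_i:i>d-d_2\}$. Their covariance matrices are $\Sigma_1$ and $\Sigma_2$. Let $S^1$ and $S^2$ be independent random walks from the origin with these step distributions. Define recursively
\begin{equation}\label{eq-X}
R_n=|\{X_0,\dots,X_{n-1}\}|,\qquad X_n=S^1_{R_n}+S^2_{n-R_n},\qquad n\geq0 .
\end{equation}
Call time $n$ \emph{fresh} if $X_n\notin\{X_0,\dots,X_{n-1}\}$. Arm 1 is pulled exactly at the fresh times, so the range $R_n$ is also the number of pulls of arm 1 before time $n$. The process $X$ is a martingale for $\cH_n=\sigma(X_0,\dots,X_n)$.

If $n$ and $n+1$ are both fresh, the second step reverses the first with probability $1/(2d_1)$. Hence
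\begin{equation}\label{eq-back}
P(\text{arm 2 is pulled at time }n,\ n+1\text{ or }n+2\mid\cH_n)\geq\frac1{2d}.
\end{equation}
Thus arm 2 is pulled infinitely often. So is arm 1, because a simple random walk leaves every finite set. In particular, $S^1$ and $S^2$ can be recovered from the path of $X$.

\subsection{A planar projection}

Define $\pi:\Z^d\to\Z^2$ by
\[
\pi(x)=
\begin{cases}
(x_1,x_2)&\text{if }d_2=1\text{ or }(d_1,d_2)=(d-1,d),\\
(x_{d-1},\,x_1+x_d)&\text{if }d_1=d-1\text{ and }2\leq d_2<d,\\
(x_{d-1},x_d)&\text{otherwise.}
\end{cases}
\]
Call a step \emph{horizontal} if its image under $\pi$ is nonzero, and call the sets $\pi^{-1}(u)$ \emph{columns}. Each arm has either no horizontal steps or exactly four, which $\pi$ maps onto the four unit vectors of $\Z^2$. If $d_2=1$, arm 1 has horizontal steps and arm 2 has none. If $d_2\geq2$, arm 2 has horizontal steps.

Let $\sigma_0=0$, and let $\sigma_i$ be the time at which the $i$th horizontal step is completed. \emph{Stage} $i$ consists of the times $\sigma_i\leq n<\sigma_{i+1}$. Write
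\[
Y_i=X_{\sigma_i},\qquad U_i=\pi(Y_i),\qquad T_i=\sigma_{i+1}-\sigma_i ,
\]
and let $F_i$ be the number of fresh times in stage $i$. The walk spends stage $i$ in the column over $U_i$. The image of a horizontal step is uniform whichever arm produces it, so $U$ is a planar simple random walk.

\medskip
\noindent\textbf{Example:} In $M_3(2,1)$ the columns are vertical lines. During a stage the walk moves up and down its column until it finds a new site, and then it changes column. Thus $F_i=1$, and the difficulty is to show that the stage lengths $T_i$ are bounded on average.

\subsection{The frequency of each arm}

For $c>0$, put $\varepsilon_c(n)=\exp(-c(\log n)^{1/3})$. This tends to zero faster than every negative power of $\log n$.

\begin{theorem}\label{thm-range}
There are constants $p=p(d,d_1,d_2)$ and $c>0$ with the following properties.
\begin{description}
\item[(i) Frequencies converge:] almost surely, $R_n=pn+O(n\,\varepsilon_c(n))$.
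\item[(ii) Neither arm is negligible:] $0<p<1$.
\end{description}
\end{theorem}

To see why the theorem holds, fix a stage $t$, a length $k$ and a large ratio $Q$. We would like the last few stages before $t$ to be disjoint from everything earlier. What happens at stage $t$ then does not depend on when the walk began.

Consider first the stages before $t-kQ$. Within the relevant ball, of radius about $\sqrt{kQ}$, they are covered by about $Q$ balls of radius $\sqrt k$. These fill a fraction $Q^{1-d/2}$ of the volume. The occupation bound converts this into a probability of contact with the last $k$ stages of at most $Q^{-1/6}$, on average over $t$ and up to logarithmic factors. Consider next the stages after $t-kQ$. With probability at least $c/\log Q$, this part of the planar walk has a cut time among its last $k$ steps.

The chance of a cut therefore decays only logarithmically in $Q$, while the chance of a contact decays as a power. Among many widely spaced values of $k$, it is likely that some value gives a cut and none gives a contact. The walk can then be restarted at regular intervals with little effect, and a law of large numbers follows. Its error is small enough that a crude lower bound on the range, off by logarithmic factors, already forces $p>0$.

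\subsection{Time-diversification and transience}

Compare the excited walk with the strategy that ignores history and pulls arm 1 with frequency $p$ on a fixed schedule. Its position is
\[
W_n=S^1_{\lfloor pn\rfloor}+S^2_{n-\lfloor pn\rfloor}.
\]
A schedule of this kind appears in Chen, Epstein and Zhang (2022, Theorem 3(v)), where alternating between two arms replicates a mixture of them.

\begin{theorem}\label{thm-bm}
Let $\Sigma=p\Sigma_1+(1-p)\Sigma_2$, which is positive definite. There is $c>0$ such that the following hold.
\begin{description}
\item[(i) A fixed schedule reproduces the walk:] almost surely,
\[
|X_n-W_n|=O(\sqrt n\,\varepsilon_c(n)).
\]
\item[(ii) The limit is Brownian:] on an extension of the probability space there is a Brownian motion $B$ with covariance $\Sigma$ such that, almost surely,
\[
|X_n-B_n|=O(\sqrt n\,\varepsilon_c(n)).
\]
In particular, $(X_{\lfloor nt\rfloor}/\sqrt n)_{0\leq t\leq1}$ converges in law to $(B_t)_{0\leq t\leq1}$.
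\end{description}
\end{theorem}

Convergence in law alone would not imply transience. The error in (ii), however, is eventually much smaller than the distance of $B$ from the origin.

\begin{theorem}\label{thm-escape}
Every balanced excited random walk in dimension $d\geq3$ is transient. More precisely, for each $\gamma>0$, almost surely,
\[
\liminf_{n\to\infty}\frac{(\log n)^\gamma\,|X_n|}{\sqrt n}=
\begin{cases}\infty&\text{if }\gamma>1/(d-2),\\ 0&\text{if }\gamma\leq1/(d-2).\end{cases}
\]
\end{theorem}

\noindent\textbf{Remark:} For $M_3(2,1)$ we have $\Sigma=\mathrm{diag}(p/2,\,p/2,\,1-p)$. Each arm alone is recurrent, so transience comes entirely from diversification between the arms over time.

\section{Concluding Comments}

The proof uses the rule of the walk mainly in two ways. The choice of arm depends only on earlier visits to the current site, and each arm is pulled within a polylogarithmic waiting time. The dispersion of the walk comes from an estimate that holds for every strategy with the second property.

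We do not identify $p$, and we do not claim that the error term is sharp. The recurrence of $M_2(1,1)$ is not addressed. That walk has no planar projection of the kind used here, and the exponent $\frac1d-\frac12$ in the proof of Lemma \ref{lem-contact} vanishes when $d=2$.

\appendix
\section{Appendix: Proofs}

Constants $c,C>0$ depend only on $d$ and may change from line to line. The integer $N$ is large, and
\[
L=\log N,\qquad h=L^{1/3}.
\]
An event depending on $N$ is \emph{overwhelming} if it fails with probability at most $Ce^{-cL^2}$. An intersection of $N^C$ such events, with uniform constants, is overwhelming. For a path $V$, write $V[a,b]=\{V_i:a\leq i\leq b\}$. Let $\Delta(x,r)$ be the set of sites within distance $r$ of $x$ that differ from $x$ only in the last $d_2$ coordinates.

We use two standard facts. First, the \emph{local bound}: after $m$ steps, a simple or lazy simple random walk in $\Z^e$ is at any given point with probability at most $C(1+m)^{-e/2}$. Second, suppose that a Markov chain spends expected time at most $a$ in a set during $m$ steps, from every starting point, where $a\geq1$. Markov's inequality and the strong Markov property then give
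\begin{equation}\label{eq-occ}
P(\text{time spent in the set during $m$ steps}>3aj)\leq2^{-j},\qquad j=1,2,\dots
\end{equation}

The first lemma collects bounds that are correct up to powers of $L$.

\begin{lemma}\label{lem-crude}
There is $C$ such that, with $\Lambda=L^C$, we have $E[T_i^2]\leq\Lambda$ for all $i\leq2N$, and the event $\Omega_N$ on which the following all hold is overwhelming.
\begin{description}
\item[(1)] No point occurs more than $L^3$ times among $U_0,\dots,U_{2N}$.
\item[(2)] Sites visited in stages $i,j<2N$ are at distance at most $\Lambda(|i-j|+1)^{1/2}$.
\item[(3)] For all $x\in\Z^d$ and $r\geq1$, at most $\Lambda r^2$ times $n<\sigma_{2N}$ satisfy $|X_n-x|\leq r$.
\item[(4)] For all $x\in\Z^d$ and integers $1\leq r\leq\sqrt N$, at most $\Lambda r^{d_2-1}$ sites of $\Delta(x,r)$ are visited before time $\sigma_{2N}$.
\end{description}
\end{lemma}

\noindent\textbf{Proof:} \textbf{Step 1: The planar walk.} By the local bound, $U$ spends expected time at most $Cr^2L$ in a disc of radius $r\geq1$ during $2N$ steps, from any starting point. By (\ref{eq-occ}), it is overwhelming that
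\begin{equation}\label{eq-disc}
|\{i\leq2N:|U_i-u|\leq r\}|\leq L^3r^2\quad\text{for all }u\in\Z^2\text{ and integers }r\geq1 .
\end{equation}
Only polynomially many discs need to be considered. This gives (1).

\smallskip
\noindent\textbf{Step 2: Stage lengths.} Suppose that $d_2\geq2$. By (\ref{eq-back}), after any history one of the next three steps is horizontal with probability at least $c$. Hence $P(T_i>u)\leq Ce^{-cu}$.

Suppose that $d_2=1$. Each pull of arm 1 ends the stage with probability $2/d_1$. So $F_i$ is geometric with this parameter, conditionally on $\cH_{\sigma_i}$. The number of sites in the column over $U_i$ that are visited before stage $i$ is
\[
H_i=\sum_{j<i:\,U_j=U_i}F_j .
\]
Fix an integer $u\geq1$. Each of the first $u$ pulls of arm 1 in stage $i$ is preceded by a possibly empty run of pulls of arm 2. Such a run is a one-dimensional simple random walk, stopped on leaving an interval of at most $H_i+u$ sites. From any starting point its mean length is at most $(H_i+u)^2$. It therefore exceeds $2u(H_i+u)^2$ steps with probability at most $2^{-u}$. Consequently,
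\[
P\big(T_i>u+2u^2(H_i+u)^2\mid\cH_{\sigma_i}\big)\leq(1-2/d_1)^u+u2^{-u}.
\]
It follows that $E[T_i^4]\leq CE[(1+H_i)^8]\leq C(1+i)^8$. Now take $u=\lceil L^2\rceil$. By (1) and the geometric tails of the $F_j$, it is overwhelming that $H_i\leq L^3u$ for all $i\leq2N$.

In both cases, then, $E[T_i^4]\leq C(1+i)^8$, and it is overwhelming that
\begin{equation}\label{eq-T}
\max_{i\leq2N}T_i\leq L^C .
\end{equation}
Applying the Cauchy--Schwarz inequality on the complement of this event gives $E[T_i^2]\leq L^C$ for $i\leq2N$.

\smallskip
\noindent\textbf{Step 3: Parts (2) and (3).} By Azuma's inequality, it is overwhelming that
\begin{equation}\label{eq-mod}
|X_n-X_{n'}|\leq L|n-n'|^{1/2}\quad\text{for all }n,n'\leq N^2 .
\end{equation}
On (\ref{eq-T}) we have $\sigma_{2N}+N\leq N^2$, so (\ref{eq-T}) and (\ref{eq-mod}) give (2). Since $|\pi(x)|\leq2|x|$, (\ref{eq-disc}) and (\ref{eq-T}) give (3).

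\smallskip
\noindent\textbf{Step 4: Part (4).} If $d_2\geq3$, this follows from (3). If $d_2=1$, then $\Delta(x,r)$ lies in one column, and it follows from (1) and (\ref{eq-T}).

Let $d_2=2$. Arm 2 does not move the first coordinate, so $X_n$ and $S^1_{R_n}$ have the same first coordinate. That coordinate is constant on $\Delta(x,r)$. By the local bound and (\ref{eq-occ}), the following is overwhelming: for every integer $r\leq\sqrt N$, the first coordinate of $S^1$ takes no value more than $L^2r$ times on any $r^2$ consecutive indices starting below $N^2$.

Divide time into intervals of length $r^2$. Distinct fresh times have distinct values of $R_n$. Hence each interval contains at most $L^2r$ fresh times $n<\sigma_{2N}$ with $X_n\in\Delta(x,r)$. If it contains any, then by (\ref{eq-mod}) the walk stays within distance $(L+1)r$ of $x$ throughout the interval. All but at most one of these intervals end before $\sigma_{2N}$, so by (3) there are at most $L^C$ of them. This proves (4), after enlarging $\Lambda$.\done

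Call $j\in\{0,\dots,n\}$ a \emph{cut time} of $V_0,\dots,V_n$ if $V[0,j]\cap V[j+1,n]=\emptyset$. The next result is from Lawler (1996, Theorems 1.1 and 1.2). The exponent equals $5/8$ by Lawler, Schramm and Werner (2001), but we use only that it is less than 1.

\begin{lemma}\label{lem-lawler}
Let $V$ be a planar simple random walk. There are $\zeta\in(0,1)$ and $c,C>0$ such that, for all $n\geq1$,
\begin{gather*}
P(V[0,n]\cap V[n+1,2n]=\emptyset)\leq Cn^{-\zeta},\\
P(V_0,\dots,V_n\text{ has at least }cn^{1-\zeta}\text{ cut times})\geq c .
\end{gather*}
\end{lemma}

\subsection{Proof of Theorem \ref{thm-range}}

We construct walks started at different stages from common inputs. Let $U$ be a planar simple random walk. Let $\omega_0,\omega_1,\dots$ be i.i.d.\ and independent of $U$, where each $\omega_i$ consists of two independent infinite lists of i.i.d.\ draws, one list for each arm. In stage $i$ the walk reads successive draws from $\omega_i$, always from the list of the arm that its rule prescribes. The first horizontal draw is replaced by the step of the same arm whose image under $\pi$ is $U_{i+1}-U_i$, and the stage ends. The replacement does not change the conditional law of the step. So this produces the balanced excited random walk.

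The \emph{walk started at stage $b$} is constructed in the same way from the inputs $(U_{i+1}-U_i,\omega_i)$ with $i\geq b$, with no sites initially visited. Its stages are numbered $b,b+1,\dots$. For $t\geq b$, let $\xi^b_t\in\R^2$ record the number of fresh times and the total number of times in its stage $t$. Thus $\xi^0_t=(F_t,T_t)$. The vector $\xi^b_t$ depends only on the inputs with indices $b,\dots,t$, and it has the law of $\xi^0_{t-b}$.

The main step is to show that restarting rarely changes a stage.

\begin{proposition}[Loss of memory]\label{prop-forget}
If $N^{1/4}\leq m\leq N^{1/2}$ and $0\leq b\leq N-m$, then
\[
\frac1m\sum_{t=b}^{b+m-1}P(\xi^0_t\neq\xi^b_t)\leq Ce^{-ch}.
\]
\end{proposition}

Four lemmas lead to the proof. The first is the bound that is uniform over strategies. Its test function solves a Monge--Amp\`ere equation with equal point masses on the target set. This is a Bellman equation, since $d\,(\det H)^{1/d}$ is the infimum of $\mathrm{tr}(\Gamma H)$ over covariance matrices $\Gamma$ of determinant one, for $H\geq0$. The variational construction used below is classical; see Aurenhammer, Hoffmann and Aronov (1998).

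\begin{lemma}\label{lem-abp}
Let $(M_t)$ be a square-integrable $\Z^d$-valued martingale for a filtration $(\cG_t)$. Let $A\subset\Z^d$ be a $\cG_0$-measurable set with $|A|\leq a$, where $a\geq1$ is constant. Let $K,w\geq1$ be integers and let $\kappa>0$. Suppose that for each $t<K$, on an event $G_t\in\cG_t$,
\[
E\big[\,|v\cdot(M_{t+w}-M_t)|\;\big|\;\cG_t\big]\geq\kappa|v|\quad\text{for all }v\in\R^d .
\]
Then
\[
\sum_{t=0}^{K-1}P(\{M_t\in A\}\cap G_t)\leq\frac{2\sqrt d\,w}{\kappa}\;a^{1/d}\,\big(E|M_{K+w}-M_0|^2\big)^{1/2}.
\]
\end{lemma}

\noindent\textbf{Proof:} \textbf{Step 1: The test function.} Fix a nonempty finite set $A$. For $\beta\in\R^A$, put
\[
\psi_\beta(q)=\max_{x\in A}(q\cdot x-\beta_x),\qquad
J(\beta)=\int_{[0,1]^d}\psi_\beta(q)\,dq+\frac1{|A|}\sum_{x\in A}\beta_x .
\]
The function $J$ is continuous, and it is unchanged when a constant is added to all the $\beta_x$. On the set $\{\min_x\beta_x=0\}$ the integral is bounded below, so $J$ tends to infinity with $|\beta|$ there. Hence $J$ has a minimizer $\beta$.

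Ties in the maximum occur only on a null set of $q$. Therefore the derivative of $J$ in $\beta_x$ is $|A|^{-1}-\mathrm{vol}(\Pi_x)$, where
\[
\Pi_x=\{q\in[0,1]^d:\psi_\beta(q)=q\cdot x-\beta_x\}.
\]
At the minimizer, each compact set $\Pi_x$ has volume $1/|A|$. Its diameter is thus at least $|A|^{-1/d}$. Define
\[
\varphi(y)=\max_{q\in[0,1]^d}\big(q\cdot y-\psi_\beta(q)\big).
\]
This function is convex and $\sqrt d$-Lipschitz. For $x\in A$ we have $\varphi(x)\leq\beta_x$, while $\varphi(y)\geq\beta_x+q\cdot(y-x)$ for all $q\in\Pi_x$ and all $y$. So every point of $\Pi_x$ is a subgradient of $\varphi$ at $x$. For $A=\emptyset$, take $\varphi=0$.

\smallskip
\noindent\textbf{Step 2: Telescoping.} Choose one such $\varphi$ for each of the countably many values of $A$. If $M_t\in A$, then $\varphi$ has subgradients $q,q'$ at $M_t$ with $|q-q'|\geq a^{-1/d}$. Put $Z=M_{t+w}-M_t$, which has conditional mean zero. On $\{M_t\in A\}\cap G_t$,
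\begin{align*}
E[\varphi(M_{t+w})-\varphi(M_t)\mid\cG_t]
&\geq E[\max(q\cdot Z,\,q'\cdot Z)\mid\cG_t]\\
&=\tfrac12E\big[\,|(q-q')\cdot Z|\;\big|\;\cG_t\big]\geq\tfrac12\kappa a^{-1/d}.
\end{align*}
Off this event the left side is nonnegative, by Jensen's inequality. The function $g(t)=E[\varphi(M_t)-\varphi(M_0)]$ is nonnegative and nondecreasing. Hence
\begin{align*}
\tfrac12\kappa a^{-1/d}\sum_{t<K}P(\{M_t\in A\}\cap G_t)
&\leq\sum_{t<K}\big(g(t+w)-g(t)\big)\\
&=\sum_{j<w}\big(g(K+j)-g(j)\big)\leq w\,g(K+w).
\end{align*}
Finally, $g(K+w)\leq\sqrt d\,E|M_{K+w}-M_0|$.\done

The stopping times $\sigma_t$ are integrable and $X$ has unit steps. So $(Y_t)$ is a square-integrable martingale for $(\cH_{\sigma_t})$, and
\begin{equation}\label{eq-var}
E|Y_t-Y_s|^2=E[\sigma_t-\sigma_s]\leq\Lambda(t-s),\qquad s\leq t\leq2N .
\end{equation}
The next lemma verifies the remaining hypothesis of Lemma \ref{lem-abp} for this martingale.

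\begin{lemma}\label{lem-ell}
There are an integer $w\leq L^C$ and events $G_t\in\cH_{\sigma_t}$, $t\leq2N$, each containing $\Omega_N$, such that on $G_t$,
\[
E\big[\,|v\cdot(Y_{t+w}-Y_t)|\;\big|\;\cH_{\sigma_t}\big]\geq c|v|\quad\text{for all }v\in\R^d .
\]
\end{lemma}

\noindent\textbf{Proof:} Let $G_t$ be the event that Lemma \ref{lem-crude}(4) holds with $\sigma_t$ in place of $\sigma_{2N}$. Condition on a history in $G_t$, and let $\mathcal V$ be the set of sites visited before time $\sigma_t$. Put $r=\lceil C_0\Lambda\rceil$ and $w=r^2+1$, where $C_0$ is a large constant.

The probability that arm 1 is not pulled at any of the times $\sigma_t,\dots,\sigma_t+r^2$ equals the probability that a random walk from $Y_t$ with the steps of arm 2 stays in $\mathcal V$ up to step $r^2$. At that step, such a walk is outside $\Delta(Y_t,2r)$ with probability at most $1/4$, by Chebyshev's inequality. By the local bound, it is in $\mathcal V\cap\Delta(Y_t,2r)$ with probability at most $C\Lambda r^{d_2-1}r^{-d_2}$, which is at most $1/4$ for large $C_0$. Together with (\ref{eq-back}), this shows that each arm is pulled during $[\sigma_t,\sigma_t+w)$ with probability at least $1/(2d)$.

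Given $v$, choose a coordinate $i$ with $|v_i|\geq|v|/\sqrt d$, and an arm that moves it. Let $\tau\geq\sigma_t$ be the first time at which that arm is pulled. Put
\[
\tau_1=\tau\wedge(\sigma_t+w),\qquad\tau_2=(\tau+1)\wedge(\sigma_t+w),\qquad Z_n=v\cdot(X_n-Y_t).
\]
Then $E|Z_{\tau_2}-Z_{\tau_1}|\geq|v_i|/(2d^2)$. Both stopping times are at most $\sigma_{t+w}$, and $|Z|$ is a submartingale with bounded increments. Optional stopping gives $E|Z_{\tau_2}-Z_{\tau_1}|\leq2E|Z_{\sigma_{t+w}}|$, which proves the claim.\done

From now on $Q=\lceil e^h\rceil$. Define the \emph{contact event} $\mathcal C_t(k)$ to be the event that some site is visited both in one of the stages $t-k,\dots,t$ and in a stage before $t-kQ$. It is empty if $t\leq kQ$.

\begin{lemma}\label{lem-contact}
Let $k\geq1$ be an integer with $K=kQ\leq N^{1/8}$. For every $0\leq s\leq N$,
\[
\frac1K\sum_{t=s}^{s+K-1}P(\mathcal C_t(k))\leq L^CQ^{-1/6}.
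\]
\end{lemma}

\noindent\textbf{Proof:} Define the $\cH_{\sigma_s}$-measurable sets
\begin{align*}
\mathcal J&=\{j\geq0:\ jk<s,\ |Y_{jk}-Y_s|\leq4\Lambda\sqrt K\},\\
A&=\{x\in\Z^d:\ |x-Y_{jk}|\leq3\Lambda\sqrt k\text{ for some }j\in\mathcal J\}.
\end{align*}
Suppose that $\Omega_N$ and $\mathcal C_t(k)$ occur, where $s\leq t<s+K$. Let $y$ be a site of contact, visited in a stage $i<t-K<s$, and put $j=\lfloor i/k\rfloor$. By Lemma \ref{lem-crude}(2),
\[
|y-Y_{jk}|\leq\Lambda\sqrt k,\qquad|y-Y_t|\leq2\Lambda\sqrt k,\qquad|Y_t-Y_s|\leq\Lambda\sqrt K .
\]
Hence $j\in\mathcal J$ and $Y_t\in A$.

On $\Omega_N$, for each $j\in\mathcal J$, the $k$ stages beginning with stage $jk$ are spent within distance $5\Lambda\sqrt K$ of $Y_s$. Lemma \ref{lem-crude}(3) gives $k|\mathcal J|\leq25\Lambda^3K$. So on $\Omega_N$ we have $|A|\leq a$, where $a=L^CQk^{d/2}$. Redefine $A$ to be empty whenever $|A|>a$. This changes nothing on $\Omega_N$.

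Apply Lemma \ref{lem-abp} to $M_t=Y_{s+t}$, using Lemma \ref{lem-ell} and (\ref{eq-var}). We obtain
\[
\sum_{t=s}^{s+K-1}P(\mathcal C_t(k)\cap\Omega_N)\leq L^C\,Q^{1/d}\sqrt k\,\sqrt K=L^CK\,Q^{\frac1d-\frac12}.
\]
The exponent is at most $-1/6$ because $d\geq3$. The probability of $\Omega_N^c$ is negligible in comparison.\done

The last lemma produces a cut time that lasts for a further factor $Q$ in time. It allows for a small obstacle $D$, which will be the part of the path seen at smaller scales.

\begin{lemma}\label{lem-cut}
Let $V$ be a planar simple random walk from $0$. There are $\eta,c>0$ and $n_0$ such that, for all $n\geq n_0$, all integers $Q\geq2$ and all $D\subset\{u\in\Z^2:|u|\leq\eta\sqrt n/2\}$,
\[
P\big(\exists\,j<n:\ (D\cup V[0,j])\cap V[j+1,2Qn]=\emptyset\big)\geq\frac c{\log Q}.
\]
\end{lemma}

\noindent\textbf{Proof:} \textbf{Step 1: A cut time away from the ends.} Call a cut time $j$ of $V_0,\dots,V_n$ \emph{central} if $\epsilon n\leq j\leq n-1-\epsilon n$. By the first bound in Lemma \ref{lem-lawler}, a time $0<j<n$ is a cut time with probability at most $C\min(j,n-j)^{-\zeta}$. So the expected number of noncentral cut times is at most $C(\epsilon n)^{1-\zeta}+C$. Combine this with Markov's inequality and the second bound in Lemma \ref{lem-lawler}. For a small fixed $\epsilon>0$ and all large $n$, a central cut time exists with probability at least some $c_0>0$.

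\smallskip
\noindent\textbf{Step 2: One piece extends beyond the other.} Let $I_j^-$ and $I_j^+$ be the smallest intervals containing the first coordinates of $V[0,j]$ and of $V[j+1,n]$.

A linear Brownian motion on $[0,1]$ attains its maximum and its minimum once each, at different times. Its ranges over $[0,u]$ and $[u,1]$ therefore differ for every $u$. Their Hausdorff distance is continuous in $u$, so it has a positive minimum almost surely. Also, planar Brownian motion almost surely avoids the origin during $[\epsilon,1]$. By Donsker's theorem we can thus fix $\eta\in(0,1)$ such that, for large $n$, the following hold together with probability at least $1-c_0/4$:
\begin{description}
\item[(a)] for all $j<n$, the Hausdorff distance between $I_j^-$ and $I_j^+$ exceeds $\eta\sqrt n$;
\item[(b)] $|V_i|>\eta\sqrt n$ for $\epsilon n\leq i\leq n$;
\item[(c)] $|V_i|\leq\rho$ for $i\leq n$, where $\rho=\sqrt n/\eta$.
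\end{description}

Let $E^+$ be the event that, for some central cut time $j$, an endpoint of $I_j^+$ is at distance more than $\eta\sqrt n$ from $I_j^-$. Define $E^-$ by exchanging the two intervals. By Step 1 and (a), $P(E^+\cup E^-)\geq3c_0/4$. Time reversal exchanges $E^+$ and $E^-$, so $P(E^+)\geq3c_0/8$. Hence $E^+$, (b) and (c) hold together with probability at least $c_0/8$.

\smallskip
\noindent\textbf{Step 3: Escape.} Let $\tau$ be the first $i\leq n$ such that $V[0,i]$ lies in the disc of radius $\rho$ about $0$ and, for some $j<i$, the set $D'=D\cup V[0,j]$ has two properties:
\begin{itemize}
\item it is disjoint from $V[j+1,i]$;
\item it lies in a half-plane, bounded by a line on which the first coordinate is constant, at distance at least $\eta\sqrt n/2$ from $V_i$.
\end{itemize}
This is a stopping time, and $P(\tau\leq n)\geq c_0/8$ by Step 2. On $\{\tau\leq n\}$ fix such a $j$. Note that $D'$ lies in the disc of radius $\rho$.

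Apply the strong Markov property three times. By gambler's ruin for the first coordinate, with probability at least $c$ the walk from $V_\tau$ leaves the disc of radius $2\rho$ before entering the half-plane. Next, with probability at least $c/\log Q$, it leaves the disc of radius $4\rho\sqrt Q$ before entering the disc of radius $\rho$. This follows by optional stopping for the potential kernel, which equals $\frac2\pi\log|u|+\mathrm{const}+O(|u|^{-2})$ (Lawler and Limic 2010, Theorem 4.4.4). Finally, by Doob's inequality, with probability at least $7/9$ it moves less than $3\rho\sqrt Q$ during the next $2Qn$ steps. On these three events the walk avoids $D'$ from time $j+1$ until after time $2Qn$.\done

\noindent\textbf{Proof of Proposition \ref{prop-forget}:} Put $k_r=Q^{2r}$ and $K_r=Q^{2r+1}$ for $r\geq0$. Let $r_*$ be the largest $r$ with $K_r\leq N^{1/8}$. Since $L=h^3$, we have $ch^2\leq r_*\leq L$.

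\smallskip
\noindent\textbf{Step 1: Some scale has a cut.} Fix $t\geq b+N^{1/8}$, and consider the reversed walk $V_j=U_{t-j}-U_t$. For $1\leq r\leq r_*$, let
\[
E_r=\{\exists\,j<k_r:\ V[0,j]\cap V[j+1,K_r]=\emptyset\}.
\]
Condition on $V_0,\dots,V_{K_{r-1}}$, which determines $E_1,\dots,E_{r-1}$. Apply Lemma \ref{lem-cut} to the continuation of $V$, with
\[
n=k_r-K_{r-1}\geq k_r/2,\qquad D=V[0,K_{r-1}]-V_{K_{r-1}} .
\]
Since $2Qn\geq K_r$, the conditional probability of $E_r$ is at least $c/h$ whenever $D$ is as small as that lemma requires. By Doob's inequality, $D$ is too large with probability at most $CK_{r-1}/k_r=C/Q$. Therefore
\begin{equation}\label{eq-nocut}
P(\text{no }E_r\text{ occurs})\leq(1-c/h)^{r_*}+Cr_*/Q\leq Ce^{-ch}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: A cut without contact erases the past.} Suppose that $E_r$ occurs with index $j$, and put $s=t-j$. Then $s>b$, $s>t-k_r$, and
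\[
U[s,t]\cap U[t-K_r,s-1]=\emptyset .
\]
Consider either the walk started at stage $0$ or the walk started at stage $b$. Its stages $s,\dots,t$ share no column with its stages $t-K_r,\dots,s-1$. Suppose that its contact event at stage $t$ and scale $k_r$ does not occur. Then stages $s,\dots,t$ also share no site with the stages before $t-K_r$. So during stages $s,\dots,t$ this walk meets no site that it visited before stage $s$.

By induction on the steps, it then pulls the same arms and takes the same steps in these stages as the walk started at stage $s$. The index $s$ depends only on $U$, so it is the same for both walks. If neither has a contact, we conclude that $\xi^0_t=\xi^s_t=\xi^b_t$.

\smallskip
\noindent\textbf{Step 3: Averaging.} The contact event of the walk started at stage $b$ has the probability of $\mathcal C_{t-b}(k_r)$. By (\ref{eq-nocut}) and Step 2, for $t\geq b+N^{1/8}$,
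\[
P(\xi^0_t\neq\xi^b_t)\leq Ce^{-ch}+\sum_{r=1}^{r_*}\big(P(\mathcal C_t(k_r))+P(\mathcal C_{t-b}(k_r))\big).
\]
An interval of $m$ stages is covered by at most $2m/K_r$ intervals of length $K_r$. By Lemma \ref{lem-contact}, the average of the last sum over $b\leq t<b+m$ is at most $L^CQ^{-1/6}\leq Ce^{-ch}$. The omitted values of $t$ form a fraction at most $2N^{-1/8}$ of the total.\done

\noindent\textbf{Proof of Theorem \ref{thm-range}:} Put
\[
\Xi_N=\sum_{t<N}\xi^0_t=(R_{\sigma_N},\sigma_N),\qquad\mu(N)=\frac{E[\Xi_N]}N .
\]

\noindent\textbf{Step 1: Comparison with independent blocks.} Let $N^{1/4}\leq m\leq N^{1/2}$ and $q=\lfloor N/m\rfloor$, and define
\[
\Xi'=\sum_{j=0}^{q-1}\ \sum_{t=jm}^{(j+1)m-1}\xi^{jm}_t .
\]
This is a sum of $q$ independent copies of $\Xi_m$. By Lemma \ref{lem-crude}, $E|\xi^b_t|^2\leq2\Lambda$ for $b\leq t\leq N$. Proposition \ref{prop-forget} and the Cauchy--Schwarz inequality give
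\[
E|\Xi_N-\Xi'|\leq L^C(Ne^{-ch}+m).
\]
Also $E|\Xi'-E\Xi'|^2\leq2\Lambda qm^2\leq2\Lambda N^{3/2}$, and $|E\Xi'-N\mu(m)|\leq L^Cm$. Powers of $L$ are absorbed by decreasing $c$. Hence
\begin{equation}\label{eq-block}
E|\Xi_N-N\mu(m)|\leq CN\varepsilon_c(N),\qquad N^{1/4}\leq m\leq N^{1/2}.
\end{equation}

\noindent\textbf{Step 2: The means converge.} Let $N_j=2^{2^j}$. By (\ref{eq-block}),
\[
|\mu(N_{j+1})-\mu(N_j)|\leq C\exp(-c2^{j/3}).
\]
So $\mu(N_j)$ has a finite limit $\mu=(\mu_1,\mu_2)$, and $|\mu(N_j)-\mu|\leq C\exp(-c2^{j/3})$. If $N_{j+1}\leq N\leq N_{j+2}$, then $m=N_j$ is allowed in (\ref{eq-block}). It follows that, for all large $N$,
\begin{equation}\label{eq-L1}
E|\Xi_N-N\mu|\leq CN\varepsilon_c(N).
\end{equation}
Since $\sigma_N\geq N$, we have $\mu_2\geq1$. Define $p=\mu_1/\mu_2$.

\smallskip
\noindent\textbf{Step 3: Proof of (i).} Put $\delta_j=\varepsilon_c(2^j)^{1/3}$. For large $j$, choose at most $C/\delta_j$ integers in $[2^j,2^{j+1}]$, including the endpoints, with gaps at most $\delta_j2^j$. By (\ref{eq-L1}) and Markov's inequality, the probability that $|\Xi_N-N\mu|>\delta_j2^j$ at one of them is at most $C\delta_j$. These probabilities are summable.

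Both coordinates of $\Xi_N$ are nondecreasing in $N$. So the Borel--Cantelli lemma gives, with a smaller $c$ and almost surely,
\[
R_{\sigma_N}=\mu_1N+O(N\varepsilon_c(N)),\qquad\sigma_N=\mu_2N+O(N\varepsilon_c(N)).
\]
For $\sigma_N\leq n<\sigma_{N+1}$ we have $R_{\sigma_N}\leq R_n\leq R_{\sigma_{N+1}}$, and (i) follows.

\smallskip
\noindent\textbf{Step 4: Proof of (ii).} The range $R_{\sigma_N}$ is at least the number of distinct points among $U_0,\dots,U_{N-1}$. On $\Omega_N$ this is at least $N/L^3$. By (\ref{eq-L1}),
\[
\mu_1\geq\frac1{2(\log N)^3}-C\varepsilon_c(N),
\]
and the right side is positive for large $N$. Hence $p>0$. By (\ref{eq-back}), $E[R_{3n}]\leq3n-n/(2d)$. Bounded convergence gives $p\leq1-1/(6d)$.\done

\subsection{Proof of Theorem \ref{thm-bm}}

The matrix $\Sigma$ is diagonal. Its diagonal entries are positive because $0<p<1$ and every coordinate is served by an arm.

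\smallskip
\noindent\textbf{Proof of (i):} By Azuma's inequality and the Borel--Cantelli lemma, almost surely for all large $n$,
\[
|S^j_a-S^j_b|\leq(\log n)\,|a-b|^{1/2}\qquad\text{for }j=1,2\text{ and all }a,b\leq n .
\]
Insert this in (\ref{eq-X}) and use Theorem \ref{thm-range}(i). We get $|X_n-W_n|=O\big((n\varepsilon_c(n))^{1/2}\log n\big)$, which is the claim with a smaller $c$.

\smallskip
\noindent\textbf{Proof of (ii):} A centered random walk with bounded i.i.d.\ steps can be coupled with a Brownian motion of the same covariance so that their difference at time $n$ is $o(n^{1/4})$ almost surely (Einmahl 1989). Apply this independently to $S^1$ and $S^2$, obtaining $B^1$ and $B^2$. Then
\[
B_t=B^1_{pt}+B^2_{(1-p)t}
\]
is a Brownian motion with covariance $\Sigma$. Rounding the time arguments costs $O(\log n)$ almost surely, so $|W_n-B_n|=o(n^{1/4})$. Together with (i), this gives the stated bound. It implies that $n^{-1/2}\sup_{t\leq1}|X_{\lfloor nt\rfloor}-B_{nt}|\to0$ almost surely. Brownian scaling gives the convergence in law.\done

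\subsection{Proof of Theorem \ref{thm-escape}}

We use the test of Dvoretzky and Erd\H{o}s (1951), in the form given by M\"orters and Peres (2010, Theorem 3.22). For standard Brownian motion in dimension $d\geq3$ and a positive increasing function $f$, the quantity $\liminf_{t\to\infty}|B_t|/f(t)$ is almost surely $\infty$ or $0$ according as
\[
\int^\infty f(t)^{d-2}\,t^{-d/2}\,dt
\]
converges or diverges. The same dichotomy holds for any positive definite covariance, by equivalence of norms.

Take $f(t)=\sqrt t\,(\log t)^{-\gamma}$ for large $t$. The integral converges exactly when $\gamma(d-2)>1$. By Theorem \ref{thm-bm}(ii), almost surely $\sup_{n\leq t\leq n+1}|X_n-B_t|=o(f(n))$. So $X$ obeys the same dichotomy. Taking $\gamma=2$ gives $|X_n|\to\infty$, and hence every site is visited only finitely often.\done

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=2pt}\small
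\item Angel, O., M. Holmes and A. Ram\'irez (2023). Balanced excited random walk in two dimensions. \emph{Ann. Probab.} 51.
\item Aurenhammer, F., F. Hoffmann and B. Aronov (1998). Minkowski-type theorems and least-squares clustering. \emph{Algorithmica} 20.
\item Benjamini, I., G. Kozma and B. Schapira (2011). A balanced excited random walk. \emph{C. R. Math. Acad. Sci. Paris} 349.
\item Benjamini, I. and D. B. Wilson (2003). Excited random walk. \emph{Electron. Commun. Probab.} 8.
\item B\'erard, J. and A. Ram\'irez (2007). Central limit theorem for the excited random walk in dimension $d\geq2$. \emph{Electron. Commun. Probab.} 12.
\item Bolthausen, E., A.-S. Sznitman and O. Zeitouni (2003). Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39.
\item Camarena, D., G. Panizo and A. Ram\'irez (2021). An overview of the balanced excited random walk. In \emph{In and Out of Equilibrium 3}. Birkh\"auser.
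\item Chen, Z., L. G. Epstein and G. Zhang (2022). Approximate optimality and the risk/reward tradeoff in a class of bandit problems. arXiv preprint.
\item Dvoretzky, A. and P. Erd\H{o}s (1951). Some problems on random walk in space. \emph{Proc. Second Berkeley Symp. Math. Statist. Probab.}
\item Einmahl, U. (1989). Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case. \emph{J. Multivariate Anal.} 28.
\item Eldan, R., F. Nazarov and Y. Peres (2018). How many matrices can be spectrally balanced simultaneously? \emph{Israel J. Math.} 224.
\item Krylov, N. V. (1980). \emph{Controlled Diffusion Processes}. Springer.
\item Lawler, G. F. (1982). Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.} 87.
\item Lawler, G. F. (1996). Cut times for simple random walk. \emph{Electron. J. Probab.} 1, paper 13.
\item Lawler, G. F. and V. Limic (2010). \emph{Random Walk: A Modern Introduction}. Cambridge University Press.
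\item Lawler, G. F., O. Schramm and W. Werner (2001). Values of Brownian intersection exponents, II: Plane exponents. \emph{Acta Math.} 187.
\item M\"orters, P. and Y. Peres (2010). \emph{Brownian Motion}. Cambridge University Press.
\item Peres, Y., S. Popov and P. Sousi (2013). On recurrence and transience of self-interacting random walks. \emph{Bull. Braz. Math. Soc.} 44.
\item Peres, Y., B. Schapira and P. Sousi (2016). Martingale defocusing and transience of a self-interacting random walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52.
\end{list}

\end{document}
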